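\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{customthm}{Theorem}
\renewcommand{\thecustomthm}{\Alph{customthm}}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}[thm]{Remarks}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\et}{\textnormal{\'et}}
\newcommand{\Hrm}{\mathrm{H}}
\newcommand{\Abb}{\mathbb{A}}
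\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Gbb}{\mathbb{G}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ocal}{\mathcal{O}}

\title{On the dimension of counterexamples to Noether's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Homogeneous spaces of linear algebraic groups, and among them the quotients that occur in Noether's problem, need not have a universally trivial Chow group of zero-cycles. We determine the least dimension of a variety that is stably birational to such an example. It is $3$ over general fields of characteristic $0$, and $4$ over the complex numbers. More generally, we prove that the torsion order of a $d$-dimensional variety stably birational to a homogeneous space divides $(d-1)!$, whatever the group and the stabilizer. It follows that neither a minimal cubic surface nor the Artin--Mumford threefold is stably birational to a homogeneous space. We also bound the torsion order of a classifying space in terms of the essential dimension, and the index of an everywhere locally soluble homogeneous space over a number field in terms of its dimension.
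\end{abstract}

{\em 2020 Mathematics subject classifications (MSC).} 14C25, 14E08, 14G12, 14M17, 19E08.

\tableofcontents

\section{Introduction} \label{sec:Intro}

\subsection{Homogeneous spaces up to stable birational equivalence} \label{subsec:Question}

Let $k$ be a field of characteristic $0$, let $H$ be a linear algebraic $k$-group, and let $V$ be a generically free representation of $H$. Noether's problem asks whether $V/H$ is rational, or at least stably rational. By the no-name lemma, $V/H$ is stably birational to the homogeneous space $\SL_n/H$, for any embedding $H \hookrightarrow \SL_n$ (see \cite{CTS07}). Saltman \cite{Sal84} and Bogomolov \cite{Bog88} showed that the answer can be negative even over $\Cbb$, by exhibiting nonzero unramified Brauer classes. All obstructions coming from unramified cohomology are controlled by the following invariant ({\em cf.} \cite{BS83, ACP17, CL17}).

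\begin{defn} \label{defn:Torsion}
Let $X$ be a smooth projective $k$-variety, and write $A_0$ for the Chow group of zero-cycles of degree $0$. The {\em torsion order} $\tau(X)$ is the least integer $N \ge 1$ that kills $A_0(X_F)$ for every field extension $F/k$ with $X(F) \neq \varnothing$. If there is no such integer, we put $\tau(X) = \infty$.
\end{defn}

The torsion order is a stable birational invariant, and it equals $1$ for retract rational varieties. When $X(k) \neq \varnothing$, the equality $\tau(X) = 1$ says that $X$ is {\em universally $\CH_0$-trivial}.

The stable birational class of a homogeneous space may contain varieties of much smaller dimension, on which the group does not act. This article is about how small they can be.

\begin{ques} \label{ques:Main}
What is the least dimension of a smooth projective variety $X$ which is stably birational to a homogeneous space of a connected linear algebraic group, and for which $\tau(X) \neq 1$?
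\end{ques}

The theorems of L\"uroth and Castelnuovo give the lower bounds $2$ over a general field and $3$ over $\Cbb$. Unirationality cannot give more, because of the Ch\^atelet surfaces and of the threefold of Artin and Mumford \cite{AM72}. In the other direction, the norm one torus of a biquadratic extension is an example of dimension $3$ (see \cite{CTS77}), and Hoshi, Kang and Yamasaki \cite{HKY23} found examples of dimension $4$ over $\Cbb$ among fields of multiplicative invariants. For tori themselves, the dimensions $2$ and $3$ are covered by the classifications of Voskresenski\u{\i} \cite{Vos67} and Kunyavski\u{\i} \cite{Kun90}. These results rest on an enumeration of lattices of small rank. They do not apply to Question \ref{ques:Main}, where only $X$ is small, while the group and the stabilizer are arbitrary. We prove that the known examples are the smallest possible.

\begin{customthm} [Theorem \ref{thm:Main}] \label{customthm:Main}
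Let $X$ be a smooth projective $k$-variety of dimension $d \ge 1$ which is stably birational to a homogeneous space of a connected linear algebraic $k$-group. Then $\tau(X)$ divides $(d-1)!$. If $k$ is algebraically closed and $d \le 3$, then $\tau(X) = 1$.
\end{customthm}

Thus, the answer to Question \ref{ques:Main} is $3$ over general fields of characteristic $0$ (already over $\Qbb$), and $4$ over $\Cbb$. In particular, the Artin--Mumford threefold is not stably birational to $V/H$ for any linear algebraic group $H$ and any generically free representation $V$.

The case of surfaces has an arithmetic interest. Harpaz and Wittenberg \cite{HW20} proved the local--global conjecture for zero-cycles for all homogeneous spaces of connected linear groups over number fields, and this conjecture is stably birational in nature. One could therefore hope to apply their theorem to surfaces with a nonconstant Brauer class. The next result shows that this is never possible.

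\begin{customthm} [Theorem \ref{thm:Surfaces}] \label{customthm:Surfaces}
If a smooth projective $k$-surface $X$ is stably birational to a homogeneous space, then $\Pic(\bar{X})$ is a direct summand of a permutation Galois module. In particular, $X$ is not a minimal cubic surface. For quartic del Pezzo surfaces with a rational point, the condition on $\Pic(\bar{X})$ is also sufficient.
\end{customthm}

Both theorems come from a statement on the field of definition of algebraic cycles.

\begin{customthm} [Theorem \ref{thm:Cycles}] \label{customthm:Cycles}
Let $Y$ be a homogeneous space with $Y(k) \neq \varnothing$, and let $X$ be any smooth projective $k$-variety. Then $K_0(X) \to K_0(X_{k(Y)})$ is surjective. For every $i \ge 1$, the cokernel of $\CH^i(X) \to \CH^i(X_{k(Y)})$ is killed by $(i-1)!$.
\end{customthm}

Statements of this type are known for function fields of quadrics and of norm varieties, by work of Vishik \cite{Vis07} and of Karpenko and Merkurjev \cite{KM13}. The work closest to ours is that of Merkurjev and Panin on the $K$-theory of toric varieties \cite{MP97}, and its application by Merkurjev to zero-cycles on $3$-dimensional tori \cite{Mer08}. From the latter we take the idea of locating $A_0$ in the kernel of the map from $\CH_0$ to $K_0$, and of studying this kernel through the Brown--Gersten--Quillen spectral sequence. For a general stabilizer, no computation of the $K$-theory of a compactification is available. We avoid it by proving Theorem \ref{customthm:Cycles} for an arbitrary second variety $X$. Its proof combines Merkurjev's comparison of equivariant and ordinary $K$-theory \cite{Mer97} with the fact that a coherent sheaf on a projective variety has no nontrivial twisted forms.

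We do not prove that the surfaces and complex threefolds in Theorem \ref{customthm:Main} are retract rational, nor that the bound $(d-1)!$ is attained for $d \ge 4$.

\subsection{Essential dimension and index} \label{subsec:Applications}

Section \ref{sec:Applications} contains two further applications. Recall that the {\em essential dimension} $\ed_k(H)$ is the least integer $e$ such that every $H$-torsor over a field extension of $k$ descends to an intermediate field of transcendence degree at most $e$ over $k$.

\begin{customthm} [Theorem \ref{thm:Essential}] \label{customthm:Essential}
Let $H \subseteq \SL_n$ be a linear algebraic $k$-group with $\ed_k(H) \le e$, where $e \ge 1$. Then the torsion order of a smooth compactification of $\SL_n/H$ divides $(e-1)!$. It equals $1$ if $k$ is algebraically closed and $e \le 3$.
\end{customthm}

Over a number field, Theorem \ref{customthm:Main} limits the failure of the Hasse principle.

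\begin{customthm} [Theorem \ref{thm:Index}] \label{customthm:Index}
Let $k$ be a number field, and let $X$ and $d$ be as in Theorem \ref{customthm:Main}. If $X$ has a zero-cycle of degree $1$ over every completion of $k$, then it has a zero-cycle of degree $(d-1)!$ over $k$.
\end{customthm}

\subsection{Notations and conventions} \label{subsec:Notation}

{\bf Fields and varieties.} All fields have characteristic $0$. We fix an algebraic closure $\bar{k}$ of $k$ and put $\bar{X} := X \times_k \bar{k}$. A {\em $k$-variety} is a geometrically integral quasi-projective $k$-scheme. For a smooth variety $Y$, we denote by $Y^c$ a smooth projective compactification. A Galois module is {\em invertible} if it is a direct summand of a finitely generated permutation module.

{\bf Homogeneous spaces.} A {\em homogeneous space} is a $k$-variety $Y$ with an action of a connected linear algebraic $k$-group $G$ such that $G(\bar{k})$ is transitive on $Y(\bar{k})$. Such a variety is smooth and geometrically unirational. If $Y(k) \neq \varnothing$, then $Y(k)$ is Zariski dense, because $G$ is unirational over $k$. The product $Y \times \Abb^r$ is a homogeneous space of $G \times \Gbb_a^r$.

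{\bf $K$-theory.} For a smooth variety $Z$, we write $K_0(Z)$ for the Grothendieck group of coherent sheaves, which is also that of vector bundles. If a group $G$ acts on $Z$, then $K_0(G,Z)$ is the Grothendieck group of $G$-equivariant coherent sheaves. The homomorphism that sends a closed point to the class of its structure sheaf is denoted by
\begin{equation*}
\iota: \CH_0(Z) \to K_0(Z).
\end{equation*}
Cohomology with coefficients in the sheaves $\Kcal_q$ is taken in the Zariski topology.

\section{Preliminary remarks} \label{sec:Preliminary}

\subsection{The torsion order} \label{subsec:Torsion}

Let $X$ be a smooth projective $k$-variety of dimension $d \ge 1$ with a point $x \in X(k)$. Let $\eta \in X(k(X))$ be its generic point, and let $N \ge 1$. The following three conditions are equivalent (see \cite{BS83}, \cite[\S 1]{ACP17} and \cite{CL17}).
\begin{enumerate}
\item[(T1)] $N$ kills $A_0(X_F)$ for every field extension $F/k$.
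\item[(T2)] $N([\eta] - [x]) = 0$ in $\CH_0(X_{k(X)})$.
\item[(T3)] $N[\Delta_X] = N[X \times x] + Z$ in $\CH_d(X \times X)$, where the cycle $Z$ is supported on $D \times X$ for some divisor $D \subset X$.
\end{enumerate}
They hold for some $N$ if $X$ is geometrically unirational. We recall two standard consequences. For the second one, compare \cite{Gil15}.

\begin{lemm} \label{lemm:Consequences}
Let $X$ be as above.
\begin{enumerate}
\item \label{lemm:Consequences1} If $\tau(X)$ divides $N$, then $N$ kills $\Br(X)/\Br(k)$.
\item \label{lemm:Consequences2} If $\tau(X) = 1$, then $\Pic(\bar{X})$ is invertible.
\end{enumerate}
\end{lemm}
\begin{proof}
\begin{enumerate}
\item The evaluation of a class $\alpha \in \Br(X)$ on zero-cycles respects rational equivalence. By (T2), we have $N\alpha(\eta) = N\alpha(x)$ in $\Br(k(X))$. Since $\Br(X)$ injects into $\Br(k(X))$, the class $N\alpha$ is constant.

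\item Let the correspondences in (T3), with $N = 1$, act on $a \in \Pic(\bar{X})$ by $\Gamma \mapsto p_{1\ast}(c_1(p_2^\ast a) \cap \Gamma)$. The diagonal acts as the identity and $X \times x$ acts as zero. The action of $Z$ factors, Galois equivariantly, through $\CH_{d-1}(\bar{D})$. This is the permutation module on the irreducible components of $\bar{D}$. \qedhere
\end{enumerate}
\end{proof}

\subsection{Equivariant \texorpdfstring{$K$}{K}-theory} \label{subsec:Equivariant}

We use the following theorem of Merkurjev (see \cite{Mer97} and the survey \cite{Mer05}).

\begin{thm} [Merkurjev] \label{thm:Merkurjev}
Let $R$ be a connected reductive $k$-group such that $\Pic(R_E) = 0$ for every finite extension $E/k$. Then the forgetful map $K_0(R,Z) \to K_0(Z)$ is surjective for every smooth $R$-variety $Z$.
\end{thm}

The hypothesis holds for the product of a semisimple simply connected group and a quasi-trivial torus.

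\begin{lemm} \label{lemm:Cover}
Every connected linear algebraic $k$-group $G$ is a quotient of a connected linear algebraic $k$-group $G'$ such that $K_0(G',Z) \to K_0(Z)$ is surjective for every smooth $G'$-variety $Z$.
\end{lemm}
\begin{proof}
Choose a Levi decomposition $G = U \rtimes L$. Let $R$ be the product of the simply connected cover of the derived subgroup of $L$ and of a quasi-trivial torus that maps onto the radical of $L$. Then $R$ maps onto $L$, and $G' := U \rtimes R$ maps onto $G$. By Theorem \ref{thm:Merkurjev}, it is enough to show that the restriction map
\begin{equation*}
K_0(G',Z) \to K_0(R,Z) = K_0(G', Z \times G'/R)
\end{equation*}
is surjective. This map is the pullback along the projection $Z \times G'/R \to Z$.

Let $U = U_0 \supseteq U_1 \supseteq \dots \supseteq U_s = 1$ be the lower central series. The $U_i$ are normal in $G'$, and each $U_{i-1}/U_i$ is a vector group on which $G'$ acts linearly. The morphism $G'/U_iR \to G'/U_{i-1}R$ has fibre $U_{i-1}/U_i$ over the base point, and $U_{i-1}R$ acts on this fibre by affine transformations. This morphism is therefore an equivariant torsor under an equivariant vector bundle. So $Z \times G'/R \to Z$ is a composite of such torsors, and the pullback is bijective by Thomason's homotopy invariance theorem \cite[Theorem 4.1]{Tho87}.
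\end{proof}

\subsection{From \texorpdfstring{$K_0$}{K0} to zero-cycles} \label{subsec:Iota}

Let $X$ be a smooth variety of dimension $d \ge 1$ over a field, and let $W \subset X$ be an integral closed subscheme of codimension $i \ge 1$. By the Riemann--Roch theorem without denominators \cite[\S 15.3]{Ful98}, we have $c_j([\Ocal_W]) = 0$ for $0 < j < i$, and
\begin{equation} \label{eq:RR}
c_i([\Ocal_W]) = (-1)^{i-1}(i-1)! \, [W] \quad \text{in } \CH^i(X).
\end{equation}
In particular, the kernel of $\iota: \CH_0(X) \to K_0(X)$ is killed by $(d-1)!$. In this subsection we remove the factor $2$ for threefolds defined over an algebraically closed field. The first step is a variant of the computations of Colliot-Th\'el\`ene and Raskind \cite{CTR85}.

\begin{lemm} \label{lemm:K2}
Suppose that $k$ is algebraically closed. Let $X$ be a smooth projective unirational threefold over $k$, and let $F/k$ be any field extension. Then $\Hrm^1(X_F,\Kcal_2)$ is generated by the images of $\Pic(X) \otimes F^\times$ and of $\Hrm^1(X,\Kcal_2)$.
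\end{lemm}
\begin{proof}
We identify $\Hrm^1(-,\Kcal_2)$ with the motivic cohomology group $\Hrm^3(-,\Zbb(2))$, on which correspondences act. The variety $X$ is simply connected, and $\Pic(X)$ is a free abelian group. Let $L_1,\dots,L_\rho$ be a basis.

Choose a decomposition (T3) with some $N \ge 1$. Let $\tilde{D}$ be the disjoint union of resolutions of singularities of the irreducible components of $D$. After replacing $N$ by a multiple, we may assume that $Z$ is the pushforward of a cycle $\tilde{Z} \in \CH^2(\tilde{D} \times X)$. Let $e \in \Hrm^3(X_F,\Zbb(2))$. The correspondence $X \times x$ sends $e$ to zero, because $\Hrm^3(F,\Zbb(2)) = 0$. The correspondence $Z$ sends $e$ into the image of the Gysin map
\begin{equation*}
\Hrm^1(\tilde{D}_F,\Zbb(1)) = \bigoplus_{\pi_0(\tilde{D})} F^\times \to \Hrm^3(X_F,\Zbb(2)).
\end{equation*}
By the projection formula, there are thus $a_1,\dots,a_\rho \in F^\times$ such that
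\begin{equation} \label{eq:Ne}
Ne = \sum_{i=1}^\rho L_i \cdot a_i.
\end{equation}

We claim that each $a_i$ is an $N$-th power. Fix an isomorphism $\mu_N \cong \Zbb/N$ over $k$. The \'etale realization of \eqref{eq:Ne} modulo $N$ reads
\begin{equation} \label{eq:NeEtale}
\sum_{i=1}^\rho c_1(L_i) \cup (a_i) = 0 \quad \text{in } \Hrm^3_{\et}(X_F,\Zbb/N).
\end{equation}
The free $\Zbb/N$-module $\Pic(X)/N$ injects into $\Hrm^2_{\et}(X,\Zbb/N)$. It is a direct summand, since the ring $\Zbb/N$ is self-injective. By Poincar\'e duality, there are classes $\gamma_j \in \Hrm^4_{\et}(X,\Zbb/N)$ such that $c_1(L_i) \cup \gamma_j$ has degree $\delta_{ij}$. Multiplying \eqref{eq:NeEtale} by $\gamma_j$ and pushing forward to $\Spec(F)$ gives $(a_j) = 0$ in $F^\times/F^{\times N}$, as claimed. Write $a_i = b_i^N$. After subtracting $\sum_i L_i \cdot b_i$ from $e$, we may assume that $Ne = 0$.

By the Merkurjev--Suslin theorem, every smooth variety $W$ over a field containing $k$ has a functorial surjection
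\begin{equation*}
\Hrm^2_{\et}(W,\Zbb/N) \to \Hrm^1(W,\Kcal_2)[N]
\end{equation*}
(see \cite{Sus87} and \cite[\S 1]{CTR85}). We have $\Hrm^1_{\et}(X_{\bar{F}},\Zbb/N) = 0$ and $\Hrm^2_{\et}(X_{\bar{F}},\Zbb/N) = \Hrm^2_{\et}(X,\Zbb/N)$. The Hochschild--Serre spectral sequence then shows that $\Hrm^2_{\et}(X_F,\Zbb/N)$ is generated by the images of $\Hrm^2_{\et}(F,\Zbb/N)$ and of $\Hrm^2_{\et}(X,\Zbb/N)$. The first of these maps to zero in $\Hrm^1(X_F,\Kcal_2)$, because $\Hrm^1(\Spec(F),\Kcal_2) = 0$. Hence $e$ comes from $\Hrm^1(X,\Kcal_2)$.
\end{proof}

\begin{prop} \label{prop:Iota}
Let $X$ be a smooth projective geometrically unirational $k$-variety of dimension $d \ge 1$. Put
\begin{equation*}
\nu_k(d) := \begin{cases} 1 & \text{if $k$ is algebraically closed and $d \le 3$,} \\ (d-1)! & \text{otherwise.} \end{cases}
\end{equation*}
Then $\nu_k(d)$ kills the kernel of $\iota: \CH_0(X_F) \to K_0(X_F)$ for every field extension $F/k$.
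\end{prop}
\begin{proof}
By \eqref{eq:RR}, we may assume that $k$ is algebraically closed and $d = 3$. Consider the Brown--Gersten--Quillen spectral sequence \cite[\S 7.5]{Qui73}
\begin{equation*}
E_2^{p,-q} = \Hrm^p(X_F,\Kcal_q) \Rightarrow K_{q-p}(X_F).
\end{equation*}
The map $\iota$ is the composite of the surjection $\CH_0(X_F) = E_2^{3,-3} \to E_\infty^{3,-3}$ and of the inclusion $E_\infty^{3,-3} \subseteq K_0(X_F)$. Only two differentials can reach this position.

The differential $d_3$ starts from a subgroup of $\Hrm^0(X_F,\Kcal_1) = F^\times$. It vanishes because $F^\times$ comes from $K_1(F)$.

The differential $d_2: \Hrm^1(X_F,\Kcal_2) \to \CH_0(X_F)$ vanishes on the image of $\Pic(X) \otimes F^\times$. Indeed, the spectral sequence is a module over $K_\ast(F)$, and $d_2$ maps $E_2^{1,-1} = \Pic(X_F)$ to $E_2^{3,-2} = 0$. It also vanishes on the image of $\Hrm^1(X,\Kcal_2)$. Indeed, it is compatible with the flat pullback from $X$, and it is zero on $X$, since the Euler characteristic shows that $\CH_0(X) = \Zbb$ injects into $K_0(X)$. By Lemma \ref{lemm:K2}, we have $d_2 = 0$. Thus $\iota$ is injective.
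\end{proof}

\section{Families of sheaves over a homogeneous space} \label{sec:Main}

In this section we prove Theorem \ref{customthm:Cycles} and then Theorem \ref{customthm:Main}.

\subsection{Rigidity} \label{subsec:Rigidity}

The following is the classical Noether--Deuring argument.

\begin{lemm} \label{lemm:NoetherDeuring}
Let $X$ be a projective variety over a field $F$. Two coherent sheaves $\Fcal$ and $\Fcal'$ on $X$ that become isomorphic over $\bar{F}$ are isomorphic.
\end{lemm}
\begin{proof}
The $F$-vector space $\Hom(\Fcal,\Fcal')$ has finite dimension, and its formation commutes with field extensions. Since $X$ is proper, the surjective homomorphisms form a Zariski open subset of the corresponding affine space. This subset is nonempty by assumption, so it has a point over the infinite field $F$. The two sheaves have the same Hilbert polynomial, so this surjection is an isomorphism.
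\end{proof}

Let $Y$ and $X$ be smooth $k$-varieties. For $\xi \in K_0(Y \times X)$, a field extension $F/k$ and a point $y \in Y(F)$, we denote by $\xi(y) \in K_0(X_F)$ the pullback of $\xi$ along $y \times \mathrm{id}_X$.

\begin{prop} \label{prop:Rigidity}
Let $Y$ be a homogeneous space and $X$ a smooth projective $k$-variety. For every $\xi \in K_0(Y \times X)$, every field extension $F/k$ and all $y, y' \in Y(F)$, we have $\xi(y) = \xi(y')$.
\end{prop}
\begin{proof}
By Lemma \ref{lemm:Cover}, we may view $Y$ as a homogeneous space of a group $G$ for which the map $K_0(G, Y \times X) \to K_0(Y \times X)$ is surjective, where $G$ acts trivially on $X$. So we may assume that $\xi$ is the class of a $G$-equivariant coherent sheaf $\Fcal$. This sheaf is flat over a dense open subset of $Y$. The translates of this subset under $G(\bar{k})$ cover $\bar{Y}$, so $\Fcal$ is flat over $Y$. Hence $\xi(y)$ and $\xi(y')$ are the classes of the ordinary restrictions $\Fcal_y$ and $\Fcal_{y'}$.

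There is an element $g \in G(\bar{F})$ with $g \cdot y = y'$. The equivariant structure at $g$ is an isomorphism between $\Fcal_y$ and $\Fcal_{y'}$ over $\bar{F}$. By Lemma \ref{lemm:NoetherDeuring}, these sheaves are isomorphic over $F$.
\end{proof}

\begin{thm} [Theorem \ref{customthm:Cycles}] \label{thm:Cycles}
Let $Y$ be a homogeneous space with $Y(k) \neq \varnothing$, and let $X$ be a smooth projective $k$-variety. Then $K_0(X) \to K_0(X_{k(Y)})$ is surjective. For every $i \ge 1$, the cokernel of $\CH^i(X) \to \CH^i(X_{k(Y)})$ is killed by $(i-1)!$.
\end{thm}
\begin{proof}
Let $y_0 \in Y(k)$, and let $\eta_Y$ be the generic point of $Y$. Every coherent sheaf on $X_{k(Y)}$ extends to $Y \times X$. So every class in $K_0(X_{k(Y)})$ has the form $\xi(\eta_Y)$ with $\xi \in K_0(Y \times X)$. By Proposition \ref{prop:Rigidity}, this class is the image of $\xi(y_0) \in K_0(X)$. In particular, its Chern classes come from $X$. The second assertion now follows from \eqref{eq:RR}.
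\end{proof}

\subsection{End of proof of the main theorem} \label{subsec:EndOfProof}

Recall the integer $\nu_k(d)$ from Proposition \ref{prop:Iota}.

\begin{prop} \label{prop:Maps}
Let $Y$ be a homogeneous space with $Y(k) \neq \varnothing$, let $U \subseteq Y$ be a dense open subset, and let $\varphi: U \to X$ be a dominant morphism to a smooth projective $k$-variety of dimension $d \ge 1$.
\begin{enumerate}
\item \label{prop:Maps1} For every field extension $F/k$ and all $y,y' \in U(F)$, the integer $\nu_k(d)$ kills the class $[\varphi(y)] - [\varphi(y')] \in \CH_0(X_F)$.
\item \label{prop:Maps2} If the generic fibre of $\varphi$ has a zero-cycle of degree $m \ge 1$, then $\tau(X)$ divides $m \, \nu_k(d)$.
\end{enumerate}
\end{prop}
\begin{proof}
\begin{enumerate}
\item Let $\Gamma \subset Y \times X$ be the closure of the graph of $\varphi$, and let $\xi := [\Ocal_\Gamma]$. Over $U$, the projection $\Gamma \to Y$ is an isomorphism. Hence $\xi(y) = \iota([\varphi(y)])$ for all $y \in U(F)$. By Proposition \ref{prop:Rigidity}, the class $[\varphi(y)] - [\varphi(y')]$ lies in the kernel of $\iota$. Since $X$ is geometrically unirational, Proposition \ref{prop:Iota} applies.

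\item Choose $y_0 \in U(k)$ and put $x := \varphi(y_0)$. Let $\eta$ be the generic point of $X$, and put $z := \nu_k(d)([\eta] - [x]) \in \CH_0(X_{k(X)})$. A closed point of the generic fibre of $\varphi$, with residue field $E$, is a point $y \in U(E)$ such that $\varphi(y) = \eta$. By \ref{prop:Maps1}, the class $z$ vanishes in $\CH_0(X_E)$. Taking the norm gives $[E:k(X)] \, z = 0$. The integer $m$ is a $\Zbb$-linear combination of such degrees, so $mz = 0$. This is (T2) with $N = m \, \nu_k(d)$. \qedhere
\end{enumerate}
\end{proof}

\begin{thm} [Theorem \ref{customthm:Main}] \label{thm:Main}
Let $X$ be a smooth projective $k$-variety of dimension $d \ge 1$ which is stably birational to a homogeneous space $Y$. Then $\tau(X)$ divides $(d-1)!$. If $k$ is algebraically closed and $d \le 3$, then $\tau(X) = 1$.
\end{thm}
\begin{proof}
After replacing $Y$ by some $Y \times \Abb^r$, we may assume that $Y$ is birational to $X \times \Abb^s$ for some $s$. The projection gives a dominant morphism from a dense open subset of $Y$ to $X$, whose generic fibre has a rational point. If $Y(k) \neq \varnothing$, we conclude by Proposition \ref{prop:Maps} \ref{prop:Maps2} with $m = 1$. This covers the case where $k$ is algebraically closed.

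In general, let $F/k$ be an extension with $X(F) \neq \varnothing$, and put $F' := F(Y)$. We have $Y(F') \neq \varnothing$, so $(d-1)!$ kills $A_0(X_{F'})$ by the first case, applied over $F'$. By the Lang--Nishimura lemma, $Y^c$ has an $F$-point. Successive specializations \cite[\S 20.3]{Ful98} along a regular system of parameters at this point give a retraction of $\CH_0(X_F) \to \CH_0(X_{F'})$. Hence $(d-1)!$ kills $A_0(X_F)$.
\end{proof}

\begin{remk} \label{remk:Sharp}
The following known examples complete the answer to Question \ref{ques:Main}.
\begin{enumerate}
\item Let $T$ be the norm one torus of a biquadratic extension of $k$. It has dimension $3$, and $\Br(T^c)/\Br(k) = \Zbb/2$ (see \cite{CTS77}). By Lemma \ref{lemm:Consequences} \ref{lemm:Consequences1} and Theorem \ref{thm:Main}, we have $\tau(T^c) = 2$.

\item By \cite{HKY23}, there is a finite subgroup $\Gamma \subset \GL_4(\Zbb)$ such that the complex fourfold $\Gbb_m^4/\Gamma$ has a nonzero unramified Brauer group. Let us recall why this fourfold is stably birational to a homogeneous space. Embed the character lattice of $\Gbb_m^4$ in a permutation $\Gamma$-lattice of rank $r$, with torsion-free cokernel. Dually, $\Gbb_m^4$ is the quotient of $\Gbb_m^r$ by a $\Gamma$-stable subtorus $S$. The group $H := S \rtimes \Gamma$ acts linearly and generically freely on $\Abb^r$, and $\Abb^r/H$ is birational to $\Gbb_m^4/\Gamma$.
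\end{enumerate}
\end{remk}

\section{Applications} \label{sec:Applications}

This section contains the proofs of Theorems \ref{customthm:Surfaces}, \ref{customthm:Essential} and \ref{customthm:Index}. We use twice the following observation. If $X$ is smooth, projective and geometrically unirational, and $F := k(X)$, then $\Pic(X_{\bar{F}}) = \Pic(\bar{X})$, and the absolute Galois group of $F$ maps onto that of $k$.

\subsection{Surfaces} \label{subsec:Surfaces}

\begin{thm} [Theorem \ref{customthm:Surfaces}] \label{thm:Surfaces}
Let $X$ be a smooth projective $k$-surface.
\begin{enumerate}
\item \label{thm:Surfaces1} If $X$ is stably birational to a homogeneous space, then $\Pic(\bar{X})$ is invertible. In particular, $X$ is not a minimal cubic surface.
\item \label{thm:Surfaces2} If $X$ is a quartic del Pezzo surface with $X(k) \neq \varnothing$ and $\Pic(\bar{X})$ is invertible, then $X$ is stably birational to a torus.
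\end{enumerate}
\end{thm}
\begin{proof}
\begin{enumerate}
\item Let $F := k(X)$. By Theorem \ref{thm:Main}, we have $\tau(X_F) = 1$. By Lemma \ref{lemm:Consequences} \ref{lemm:Consequences2}, the module $\Pic(\bar{X})$ is a direct summand of a permutation module $P$ over the absolute Galois group of $F$. Take invariants under the kernel of the map onto the absolute Galois group of $k$. This leaves $\Pic(\bar{X})$ unchanged and turns $P$ into a permutation module over $k$. So $\Pic(\bar{X})$ is invertible.

It follows that $\Hrm^1(E,\Pic(\bar{X})) = 0$ for every finite extension $E/k$. Tschinkel and Yang \cite{TY20} showed that no minimal cubic surface has this property.

\item Let $T$ be the torus with character module $\Pic(\bar{X})$. By assumption, there is a torus $T'$ such that $T \times T'$ is quasi-trivial, hence rational. Choose a universal torsor $\mathcal{T} \to X$ that is trivial over some $k$-point. Tschinkel and Zhang \cite[Theorem 3.4]{TZ26} proved that a universal torsor over a quartic del Pezzo surface is $k$-rational as soon as it has a $k$-point. On the other hand, $\Hrm^1(k(X),T) = 0$, so $\mathcal{T}$ is birational to $X \times T$. Therefore $X \times T \times T'$ is birational to $\mathcal{T} \times T'$, and $X$ is stably birational to $T'$. \qedhere
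\end{enumerate}
\end{proof}

\subsection{Groups of small essential dimension} \label{subsec:Essential}

\begin{thm} [Theorem \ref{customthm:Essential}] \label{thm:Essential}
Let $H \subseteq \SL_n$ be a linear algebraic $k$-group with $\ed_k(H) \le e$, where $e \ge 1$, and let $Y := \SL_n/H$. Then $\tau(Y^c)$ divides $(e-1)!$. If $k$ is algebraically closed and $e \le 3$, then $\tau(Y^c) = 1$.
\end{thm}
\begin{proof}
We may assume that $\dim(Y) \ge 1$. For every field $F \supseteq k$, we have $\Hrm^1(F,\SL_n) = 1$. Taking fibres of $\SL_n \to Y$ thus identifies $\Hrm^1(F,H)$ with the set of orbits of $\SL_n(F)$ on $Y(F)$. Since $\SL_n(F)$ is generated by elementary matrices, two points of the same orbit are joined by a chain of affine lines. In particular, they have the same class in $\CH_0(Y^c_F)$.

Let $K := k(Y)$, and let $\eta \in Y(K)$ be the generic point. The $H$-torsor above $\eta$ descends to a subfield $K_0 \subseteq K$ of transcendence degree $d \le e$ over $k$. So there is a point $y_1 \in Y(K_0)$ such that $[\eta] = [y_1]$ in $\CH_0(Y^c_K)$. If $d = 0$, then $K_0 = k$, and (T2) holds with $N = 1$.

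Suppose that $d \ge 1$. Choose a smooth projective model $X$ of $K_0$ on which $y_1$ extends to a morphism $\psi: X \to Y^c$. The inclusion $K_0 \subseteq K$ gives a dominant morphism $\varphi: U \to X$ from a dense open subset of $Y$, and $\psi(\varphi(\eta)) = y_1$. Choose $y_0 \in U(k)$. By Proposition \ref{prop:Maps} \ref{prop:Maps1}, the integer $\nu_k(d)$ kills $[\varphi(\eta)] - [\varphi(y_0)]$ in $\CH_0(X_K)$. Applying $\psi_\ast$ shows that it kills $[\eta] - [\psi(\varphi(y_0))]$ in $\CH_0(Y^c_K)$. Hence $\tau(Y^c)$ divides $\nu_k(d)$, which divides $\nu_k(e)$.
\end{proof}

\subsection{The index over number fields} \label{subsec:Index}

Harpaz and Wittenberg \cite[Th\'eor\`eme A]{HW20} proved Conjecture (E) of Colliot-Th\'el\`ene, Sansuc, Kato and Saito for the smooth compactifications of homogeneous spaces over number fields. This conjecture is a stable birational invariant. We need only the following consequence. {\em Let $X$ be a smooth projective variety over a number field, stably birational to a homogeneous space. If there is a family of local zero-cycles on $X$, all of degree $N$, that is orthogonal to $\Br(X)$ for the Brauer--Manin pairing, then $X$ has a zero-cycle of degree $N$.}

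\begin{thm} [Theorem \ref{customthm:Index}] \label{thm:Index}
Let $X$ be a smooth projective variety of dimension $d \ge 1$ over a number field $k$, stably birational to a homogeneous space. If $X$ has a zero-cycle $z_v$ of degree $1$ over each completion $k_v$, then it has a zero-cycle of degree $(d-1)!$ over $k$.
\end{thm}
\begin{proof}
Put $N := (d-1)!$ and $F := k(X)$, and let $\alpha \in \Br(X)$. By Theorem \ref{thm:Main} and Lemma \ref{lemm:Consequences} \ref{lemm:Consequences1}, the image of $N\alpha$ in $\Br(X_F)$ comes from $\Br(F)$. The map $\Br(\bar{X}) \to \Br(X_{\bar{F}})$ is injective, so $N\alpha$ vanishes in $\Br(\bar{X})$. It therefore has a class in $\Hrm^1(k,\Pic(\bar{X}))$. This class is zero, because it dies under the injective inflation map to $\Hrm^1(F,\Pic(\bar{X}))$. Hence $N\alpha$ comes from a class $\beta \in \Br(k)$. By the global reciprocity law,
\begin{equation*}
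\sum_v \operatorname{inv}_v \alpha(Nz_v) = \sum_v \operatorname{inv}_v \beta = 0.
\end{equation*}
So the family $(Nz_v)_v$ is orthogonal to $\Br(X)$, and the theorem of Harpaz and Wittenberg provides a zero-cycle of degree $N$ on $X$.
\end{proof}

\end{document}
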